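# Diffusion and Absorption Along Leaves: Positive Scalar Curvature on Foliated Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We adapt the diffusion and absorption in Bartnik's quasi-spherical equation to foliations. Consider any metric on the leaves of a codimension-one foliation of a closed manifold. After an arbitrarily small conformal change, it extends to a Riemannian metric whose scalar curvature is at least that of the leaves, up to an arbitrarily small error. Hence positive scalar curvature along the leaves implies positive scalar curvature on the manifold. This answers a question of Zimmer in codimension one, with no assumption on dimension, spin structure or fundamental group. It also answers the question for all foliations of manifolds of dimension at most four. A second deformation gives the same answer in any codimension when the linear holonomy preserves a flag with conformal quotients.

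## 1. Introduction

Positive scalar curvature passes from the fibers of a compact fiber bundle to its total space, because enlarging the base makes all other contributions to the curvature negligible. For a foliation this argument breaks down. Holonomy expands and contracts the transverse directions, and the resulting curvature terms survive rescaling.

In this paper we control these terms by deformations of quasi-spherical type. Throughout, $M$ is a closed connected manifold of dimension $n\ge3$, and $\mathcal F$ is a smooth foliation with tangent bundle $F$ and normal bundle $Q=TM/F$. Nothing is assumed orientable. A *leafwise metric* is a metric $\gamma$ on $F$, smooth unless stated otherwise, and $R_\gamma$ denotes the scalar curvature of the leaves. An *extension* of $\gamma$ is a Riemannian metric $\bar g$ on $M$ with $\bar g|_F=\gamma$.

Our first result says that in codimension one, holonomy costs arbitrarily little scalar curvature.

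**Theorem 1.1.** *Let $\mathcal F$ have codimension one, and let $\bar g$ be an extension of a leafwise metric $\gamma$. For every $\varepsilon>0$ there is a smooth metric $g\ge(1-\varepsilon)\bar g$ on $M$ such that*
$$R_g\ge R_\gamma-\varepsilon\qquad\text{and}\qquad g|_F=\phi\,\gamma\quad\text{with }|\phi-1|\le\varepsilon .$$

In higher codimension we deform the leaves themselves, under a condition on the holonomy.

**Definition 1.2.** An *invariant conformal flag* consists of continuous subbundles $0=Q_0\subset Q_1\subset\dots\subset Q_k=Q$ and continuous conformal structures on the quotients $Q_i/Q_{i-1}$, all preserved by the linear holonomy along paths in leaves.

Riemannian foliations and transversely conformal foliations have such a flag. So do transversely holomorphic foliations of complex codimension one.

**Theorem 1.3.** *If $\mathcal F$ has an invariant conformal flag and a leafwise metric with $R_\gamma>0$, then $M$ admits a metric of positive scalar curvature.*

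The metrics in Theorem 1.1 come from Bartnik's construction [Ba]. In codimension one, both $F$ and $F^\perp$ are integrable. Thus $M$ is covered by *flow boxes* with coordinates $(x,t)$ in which the leaves are level sets of $t$ and $\bar g=N^2dt^2+\gamma_t$. For a positive function $U$ on $M$, put
$$g_U=U^2N^2dt^2+\gamma_t,\qquad PU=N^{-1}\Delta_{\gamma_t}(NU).\tag{1.1}$$
A change of flow box multiplies $N$ by a function of $t$, so $g_U$ and the linear operator $P$ are globally defined. The part of $R_{g_U}$ that survives multiplication of $U$ by a large constant is $R_\gamma-2PU/U$.

We borrow the main idea from Wang and Wei [WW]. On a neck $\Sigma\times[0,1]$ they prescribe a scalar curvature slightly below that of the slices. This turns the quasi-spherical equation into $\partial_su=u^2(\Delta u-\lambda u)$, and the absorbing term $-\lambda u$ gives bounds independent of the initial data. On a foliated manifold there is no transverse time, and the leaves need not be mean convex. We therefore let the same combination of diffusion and absorption act in an auxiliary time:
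$$\partial_su=Pu-\lambda(u-1),\qquad u(\cdot,0)=1.\tag{1.2}$$
The solution need not stay bounded as $s\to\infty$, but it obeys the following estimates.

**Theorem 1.4.** *Let $K=\max_M|P1|$, and let $d\bar\mu$ and $V$ be the volume measure and the volume of $\bar g$. For $0<\lambda\le1$, problem (1.2) has a smooth solution on $M\times[0,\infty)$. At every time $s$,*
$$u\ge\frac{\lambda}{\lambda+K},\qquad \int_Mu\,d\bar\mu=V,\qquad|\partial_su|\le Ku,\qquad\int_M|\partial_su|\,d\bar\mu\le KVe^{-\lambda s}.\tag{1.3}$$
*Moreover, there is a constant $C_S=C_S(M,\mathcal F,\bar g)$ with the following property. If $\Lambda$ is a constant and $U=\Lambda u(\cdot,s)\ge1$, then $(M,g_U)$ satisfies*
$$\|f\|_{L^{2n/(n-2)}}^2\le C_S\int_M\big(|\nabla f|^2+f^2\big)\qquad\text{for all }f\in W^{1,2}(M).\tag{1.4}$$

Theorems 1.1 and 1.3 address the following question, which goes back at least to Zimmer's appendix [Zi]. See also the discussions in [Zh] and [Gr].

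**Question 1.5 (Zimmer).** *If a closed manifold has a foliation with a leafwise metric of positive scalar curvature, does it admit a metric of positive scalar curvature?*

Connes [Co] showed that $\hat A(M)=0$ under this hypothesis when $M$ is oriented and $F$ is spin. Zhang [Zh] proved that the $\alpha$-invariant vanishes when $M$ is spin, and that tori carry no such foliation. With the classification theorems of Gromov–Lawson and Stolz, he deduced a positive answer for simply connected manifolds of dimension at least five. Benameur and Heitsch [BH] obtained enlargeability obstructions for spin foliations.

These results show that particular index obstructions vanish. For general fundamental groups, and in dimension four, such vanishing does not produce a metric. We know of no earlier answer in codimension one or in dimension four. Our constructions settle both cases.

**Corollary 1.6.** *Let $\mathcal F$ have codimension one.*

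*(a) If $R_\gamma>0$, then $M$ admits a metric of positive scalar curvature.*

*(b) If $R_\gamma\ge0$, then the Yamabe invariant of $M$ is nonnegative.*

**Corollary 1.7.** *Question 1.5 has a positive answer for every foliation of a closed manifold of dimension at most four.*

Every obstruction to positive scalar curvature therefore obstructs these foliations. For example, an oriented four-manifold with $b^+\ge2$ and a nonzero Seiberg–Witten invariant has no foliation with $R_\gamma>0$, by [Wi]. Likewise, the rational inessentiality theorem of the recent preprint [OA] extends to the foliations in Theorem 1.3, with no spin hypothesis.

For an example in part (b), let $X$ be a quintic surface blown up at one point, and let $M=X\,\#\,28(S^1\times S^3)$. Since $\chi(M)=0$, this manifold has codimension-one foliations [Th]. Its Yamabe invariant is negative [Le, Pe], so none of them has a leafwise metric with $R_\gamma\ge0$. Yet $M$ is homeomorphic to a manifold of positive scalar curvature.

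We do not settle Question 1.5 in full. Our methods leave open the case in which $n\ge5$, the codimension is at least two, and there is no invariant conformal flag.

The proofs run as follows. By (1.3), the inequality $Pu\le\lambda u$ fails only by an error that is bounded relative to $u$ and small in $L^1$. The uniform Sobolev inequality lets us remove this error by a conformal factor close to $1$, which proves Theorem 1.1. Leafwise diffusion of volume underlies Garnett's harmonic measures [Ga]. The use of a weighted transverse measure as a new coordinate is familiar from Deroin, Kleptsyn and Navas [DKN].

For Theorem 1.3 we make a quasi-spherical deformation inside each leaf. Its slices come from a mean curvature equation with an absorbing term, a form of the regularized Jang equation of Schoen and Yau [SY]. This gives a second proof of Corollary 1.6(a), but it changes the leafwise metric substantially.

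*Organization.* Theorem 1.4 is proved in Section 2. Section 3 contains the proofs of Theorem 1.1 and Corollary 1.6, and Section 4 those of Theorem 1.3 and Corollary 1.7.

## 2. Proof of Theorem 1.4

We first record two properties of $P$. In a flow box, $d\bar\mu=N\,d\mu_{\gamma_t}dt$. A partition of unity and the divergence theorem on each plaque give
$$\int_MPz\,d\bar\mu=0\qquad\text{for all }z\in C^\infty(M).\tag{2.1}$$

Next, $Pz=\Delta_\gamma z+2\langle d\log N,dz\rangle_\gamma+(P1)z$, so the maximum principle holds in the following form for smooth $z$:
$$\partial_sz\ge(P-\lambda)z\ \text{ and }\ z(\cdot,0)\ge0\quad\Longrightarrow\quad z\ge0.\tag{2.2}$$
Indeed, $e^{-(K+1)s}z$ cannot have a negative minimum on $M\times[0,s_0]$.

**Proof of Theorem 1.4.** *Existence.* We use the usual energy method for degenerate parabolic equations [OR]. By local orthonormal frames and a partition of unity, write $P=\sum_aX_a^2+X_0+P1$ with smooth vector fields $X_a$.

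Let $X$ be a vector field and $D$ a differential operator of order at most $k$. Then
$$DX^2=X^2D+2X[D,X]+[[D,X],X],$$
and both commutators have order at most $k$. Integration by parts gives
$$\langle DX^2z,Dz\rangle_{L^2}\le-\|XDz\|_{L^2}^2+C\|XDz\|_{L^2}\|z\|_{H^k}+C\|z\|_{H^k}^2\le C'\|z\|_{H^k}^2 .$$
Similarly, $\langle DXz,Dz\rangle_{L^2}\le C\|z\|_{H^k}^2$.

The same estimates apply to $\Delta_{\bar g}$. Hence $P_\delta=P+\delta\Delta_{\bar g}$ satisfies $\langle P_\delta z,z\rangle_{H^k}\le C_k\|z\|_{H^k}^2$, uniformly for $0<\delta\le1$. With $P_\delta$ in place of $P$, problem (1.2) is strictly parabolic. By Gronwall's inequality, its solutions are bounded in every $H^k$ on finite time intervals, uniformly in $\delta$. A subsequence converges as $\delta\to0$ to a smooth solution of (1.2). The homogeneous equation is solved in the same way.

*Proof of (1.3).* Let $m_0=\lambda/(\lambda+K)\le1$. The function $z=u-m_0$ satisfies
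$$\partial_sz-(P-\lambda)z=\lambda+(P1-\lambda)m_0\ge0,$$
so $u\ge m_0$ by (2.2). By (2.1),
$$\frac d{ds}\int_M(u-1)\,d\bar\mu=-\lambda\int_M(u-1)\,d\bar\mu,$$
and therefore $\int_Mu\,d\bar\mu=V$.

The function $v=\partial_su$ solves $\partial_sv=(P-\lambda)v$ with $v(\cdot,0)=P1$. Applying (2.2) to $Ku\pm v$ gives $|v|\le Ku$.

Let $y$ solve $\partial_sy=(P-\lambda)y$ with $y(\cdot,0)=K$. Then $|v|\le y$ by (2.2), and $\int_My\,d\bar\mu=KVe^{-\lambda s}$ by (2.1). This proves (1.3).

*Proof of (1.4).* At a fixed time we have
$$\frac{Pu}u=\lambda-\frac\lambda u+\frac vu,\qquad\text{so}\qquad\Big|\frac{Pu}u\Big|\le2K+1.\tag{2.3}$$
Fix finitely many flow boxes $B_2\times(-2,2)$, each relatively compact in a larger flow box, such that the sets $B_1\times(-1,1)$ cover $M$. On each plaque $B_2\times\{t\}$, the positive function $Nu$ solves $\Delta_{\gamma_t}(Nu)=q\,Nu$ with $|q|\le2K+1$. The elliptic Harnack inequality [GT, Corollary 8.21] gives
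$$C^{-1}U(0,t)\le U(x,t)\le C\,U(0,t)\qquad(x\in B_1),$$
with $C$ independent of $t,\lambda,s$ and $\Lambda$.

Introduce the coordinate $\tau=\int_0^tU(0,t')\,dt'$. On $B_1\times(-1,1)$,
$$g_U=\Big(\frac{N\,U(x,t)}{U(0,t)}\Big)^2d\tau^2+\gamma_t .$$
This metric is uniformly equivalent to $d\tau^2+|dx|^2$.

Let $\{\zeta_a\}$ be a fixed partition of unity subordinate to the smaller boxes. Since $g_U\ge\bar g$, we have $|d\zeta_a|_{g_U}\le|d\zeta_a|_{\bar g}$. Apply the Euclidean Sobolev inequality to each compactly supported function $\zeta_af$ in the coordinates $(x,\tau)$, and sum over $a$. This gives (1.4). ∎

## 3. Proofs of Theorem 1.1 and Corollary 1.6

Let $\nu$ be a local unit normal to the leaves for $g_U$. Let $A$ be their second fundamental form and $H=\operatorname{div}\nu$ their mean curvature. The vector field $Z=H\nu$ does not depend on the sign of $\nu$, so it is globally defined. Bars denote the corresponding quantities for $\bar g$.

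**Lemma 3.1.** *We have $A=\bar A/U$, $H=\bar H/U$, $d\mu_{g_U}=U\,d\bar\mu$, and*
$$R_{g_U}=R_\gamma-\frac{2PU}U-2\operatorname{div}_{g_U}Z+H^2-|A|^2.\tag{3.1}$$

**Proof.** The first three identities follow from (1.1). In a flow box, the leaves move with normal speed $NU$. The variation of mean curvature and the Gauss equation read
$$\nu(H)=-\frac{\Delta_{\gamma_t}(NU)}{NU}-|A|^2-\operatorname{Ric}(\nu,\nu),$$
$$R_{g_U}=R_\gamma+2\operatorname{Ric}(\nu,\nu)+|A|^2-H^2 .$$
Eliminate the Ricci term and use $\operatorname{div}Z=\nu(H)+H^2$. ∎

Put $c_n=4(n-1)/(n-2)$, and note that $c_n>4$. The next lemma supplies the conformal factor. Its constants do not depend on the volume, which will be large in our application.

**Lemma 3.2.** *Given $n$, $C_S$ and $K$, there are $\eta_0,C_0>0$ with the following property. Let $(M^n,g)$ satisfy (1.4). Let $b$ be a smooth function and $Z$ a smooth vector field with*
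$$|b|\le2K,\qquad|Z|\le1,\qquad\int_M\big(|b|+|Z|^2\big)\le\eta\le\eta_0 .$$
*Set $\Phi=b+2\operatorname{div}Z$. Then the equation*
$$-c_n\Delta w+w=\Phi\,(1+w)\tag{3.2}$$
*has a smooth solution with $|w|\le C_0\eta^{1/n}\le\frac12$.*

**Proof.** Write $\beta=|b|+|Z|^2$, $\chi=n/(n-2)$ and $\|f\|_*^2=\int(|\nabla f|^2+f^2)$. Integration by parts, Hölder's inequality and (1.4) give
$$\int\Phi f^2\le\int|\nabla f|^2+4\int\beta f^2\le\int|\nabla f|^2+4C_S\|\beta\|_{L^{n/2}}\|f\|_*^2 .$$
Since $\beta\le2K+1$ and $\int\beta\le\eta_0$, we may choose $\eta_0$ so small that
$$\int\big(c_n|\nabla f|^2+f^2-\Phi f^2\big)\ge\tfrac12\|f\|_*^2 .\tag{3.3}$$
Hence (3.2) has a unique solution, and this solution is smooth.

We bound $w$ by De Giorgi–Stampacchia iteration. Fix a sign. For $0\le k\le1$, let
$$f_k=(\pm w-k)_+,\qquad E_k=\{\pm w>k\},\qquad J(k)=\int_{E_k}\beta .$$
Multiplying (3.2) by $\pm f_k$ and integrating, we obtain
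$$\int\big(c_n|\nabla f_k|^2+f_k^2-\Phi f_k^2\big)+k\int f_k=\pm(1\pm k)\int\Phi f_k .$$
By (3.3) and the inequality $b^2\le2K|b|$,
$$\tfrac12\|f_k\|_*^2\le\int_{E_k}\big(2|b|f_k+4|Z||\nabla f_k|\big)\le CJ(k)^{1/2}\|f_k\|_* .\tag{3.4}$$
For $k<l\le1$, it follows from (1.4) and (3.4) that
$$J(l)\le(2K+1)|E_l|\le\frac{2K+1}{(l-k)^{2\chi}}\int f_k^{2\chi}\le\frac{C_1}{(l-k)^{2\chi}}\,J(k)^\chi .$$

Choose $C_0$ with $C_14^\chi C_0^{-2\chi}\le2^{-n}$. Decrease $\eta_0$ so that $d=C_0\eta^{1/n}\le\frac12$, and set $k_i=d(1-2^{-i})$. Since $J(0)\le\eta$ and $(n-2)\chi=n$, induction gives $J(k_i)\le2^{-ni}\eta$. Thus $J(d)=0$, and (3.4) gives $f_d=0$. ∎

**Proof of Theorem 1.1.** Let $0<\lambda\le1$, $m\ge1$ and $s>0$ be parameters. Let $u$ be the solution of (1.2) at time $s$, and set
$$\Lambda=\frac{(1+K)m}\lambda,\qquad U=\Lambda u,\qquad b=\frac{2\,\partial_su}u .$$
Below, $C$ depends only on $(M,\mathcal F,\bar g)$. Theorem 1.4 shows that $U\ge m$ and that $g_U$ satisfies (1.4). Together with Lemma 3.1, it also gives
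$$|A|+|Z|\le\frac CU\le\frac Cm,\qquad\int|Z|^2d\mu_{g_U}\le\frac Cm,\tag{3.5}$$
$$|b|\le2K,\qquad\int|b|\,d\mu_{g_U}\le2\Lambda KVe^{-\lambda s}.\tag{3.6}$$
By (2.3) and (3.1), the function $\Phi=b+2\operatorname{div}_{g_U}Z$ satisfies
$$R_{g_U}+\Phi\ge R_\gamma-2\lambda+H^2-|A|^2.\tag{3.7}$$

Given $0<\eta\le\min\{\eta_0,1\}$, choose the parameters in the following order. First take $\lambda=\eta$. Next take $m$ so large that $|Z|\le1$, $|A|^2\le\eta$ and $\int|Z|^2d\mu_{g_U}\le\eta/2$ for every $s$. Finally, take $s$ so large that $\int|b|\,d\mu_{g_U}\le\eta/2$.

Let $w$ be given by Lemma 3.2 on $(M,g_U)$, and define
$$\phi=(1+w)^{4/(n-2)},\qquad g=\phi\,g_U .$$
By (3.2) and (3.7),
$$\phi R_g=R_{g_U}-\frac{c_n\Delta w}{1+w}=R_{g_U}+\Phi-\frac w{1+w}\ge R_\gamma-3\eta-2C_0\eta^{1/n}.$$
Also $g|_F=\phi\gamma$ and $g\ge\phi\bar g$. As $\eta\to0$, the factor $\phi$ tends to $1$ uniformly. Since $R_\gamma$ is bounded, the theorem follows. ∎

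**Proof of Corollary 1.6.** Part (a) is Theorem 1.1 with $\varepsilon<\min_MR_\gamma$.

For (b), we use the metrics $g_U$ above. Since $|Z|^2=H^2$ and $c_n>4$,
$$\int\big(c_n|\nabla f|^2-2f^2\operatorname{div}Z+H^2f^2\big)\ge\int|2\nabla f+fZ|^2\ge0 .$$
Thus (3.7), the hypothesis $R_\gamma\ge0$ and Hölder's inequality bound the Yamabe constant from below:
$$Y(M,[g_U])\ge-\big\|\,2\lambda+|b|+|A|^2\big\|_{L^{n/2}(g_U)} .$$
Take $m=\lambda^{-1/4}$. The volume of $g_U$ is $\Lambda V$, so
$$\int\lambda^{n/2}d\mu_{g_U}\le C\lambda^{\frac n2-\frac54},\qquad\int|A|^nd\mu_{g_U}\le Cm^{1-n}.$$
Both bounds tend to zero with $\lambda$, uniformly in $s$. For fixed $\lambda$, (3.6) shows that $\|b\|_{L^{n/2}}\to0$ as $s\to\infty$. Hence the supremum of the Yamabe constants of $M$ is nonnegative. ∎

**Remark 3.3.** The conformal step cannot be omitted from this construction. Let $(x,y)$ be angular coordinates on $T^2$, and consider on $S^2\times T^2$
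$$\theta=dy+a\sin y\,dx,\qquad F=\ker\theta,\qquad\bar g=g_{S^2}+dx^2+\theta^2 .$$
The leaves are totally geodesic, and $R_\gamma=2$. On the closed leaf $\{y=0\}$ we have $PU=\Delta_\gamma U-2a\,\partial_xU+a^2U$. At a minimum of $U$ on this leaf, (3.1) gives $R_{g_U}\le2-2a^2$. For $a>1$, therefore, no metric $g_U$ has positive scalar curvature.

## 4. Proofs of Theorem 1.3 and Corollary 1.7

In this section the codimension is arbitrary. Let $p$ be the dimension of the leaves. The hypothesis $R_\gamma>0$ forces $p\ge2$.

We write $\nabla$ for the Bott connection on $Q$. In a foliation chart $(x,y)$ with leaves $\{y=\text{const}\}$, this is the flat connection along the leaves for which the classes of the $\partial/\partial y^\alpha$ are parallel. Its parallel transport is the linear holonomy. We begin with what transverse rescaling gives by itself.

**Lemma 4.1.** *Suppose there are smooth metrics $\gamma$ on $F$ and $h$ on $Q$ with $R_\gamma>\frac14|\nabla h|^2$, where the norm is taken with $\gamma$ and $h$. Then $M$ admits a metric of positive scalar curvature.*

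**Proof.** Identify $Q$ with a complement of $F$, and let $g_\Lambda=\gamma\oplus\Lambda^2h$. In a foliation chart, substitute $y=y_0+z/\Lambda$. As $\Lambda\to\infty$, the metric $g_\Lambda$ converges smoothly, and locally uniformly in $y_0$, to
$$\gamma(x,y_0)+h_{\alpha\beta}(x,y_0)\,dz^\alpha dz^\beta .$$
The scalar curvature of this limit is
$$R_\gamma-2\operatorname{div}_\gamma\kappa-|\kappa|^2-\tfrac14|\nabla h|^2,$$
where $\kappa$ is the leafwise gradient of $\frac12\log\det(h_{\alpha\beta})$. The field $\kappa$ is globally defined, and $\operatorname{div}_{g_\Lambda}\kappa=\operatorname{div}_\gamma\kappa+|\kappa|^2$. Hence, uniformly on $M$,
$$R_{g_\Lambda}=R_\gamma-\tfrac14|\nabla h|^2-2\operatorname{div}_{g_\Lambda}\kappa+|\kappa|^2+o(1).$$

For large $\Lambda$ and every $f\ne0$, integration by parts gives
$$\int\big(c_n|\nabla f|^2+R_{g_\Lambda}f^2\big)>\int|2\nabla f+f\kappa|^2\ge0 .$$
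So the conformal Laplacian is positive, and its first eigenfunction defines a conformal metric of positive scalar curvature. ∎

Call a tensor *tangentially smooth* if, in foliation charts, all its derivatives in $x$ exist and are continuous in $(x,y)$. By mollification, such a tensor can be approximated by smooth ones, uniformly together with any finite number of leafwise derivatives. In the next two lemmas, all derivatives are taken along the leaves.

**Lemma 4.2.** *Let $\gamma$ be a leafwise metric and $\omega$ a closed leafwise $1$-form, both tangentially smooth. For every $\lambda>0$ there is a tangentially smooth function $w$ such that*
$$\operatorname{div}_\gamma(\Theta\xi)=\lambda w,\qquad\text{where}\quad\xi=\omega+dw,\quad\Theta=(1+|\xi|_\gamma^2)^{-1/2}.\tag{4.1}$$
*The metric $\hat\gamma=\gamma+\xi\otimes\xi$ satisfies*
$$R_{\hat\gamma}-2\Theta^{-1}\Delta_{\hat\gamma}\Theta\ge R_\gamma-2\lambda|\omega|_\gamma .\tag{4.2}$$

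Where $\xi\neq0$, the metric $\hat\gamma$ is the quasi-spherical deformation of $\gamma$ with slices tangent to $\ker\xi$ and lapse $1/\Theta$.

**Proof.** Let $L$ be the universal cover of a leaf, and write $\omega=df_0$ on $L$. Since $M$ is compact, $L$ has bounded geometry and $\omega$ is bounded with all its derivatives. These bounds, and the constants below, are independent of the leaf.

We use the Omori–Yau maximum principle [Om]. On a complete manifold of bounded curvature, every bounded $C^2$ function $\psi$ has a sequence of points along which $\psi\to\sup\psi$, $|d\psi|\to0$ and $\operatorname{Hess}\psi\le o(1)$.

*Step 1: the curvature inequality.* Let $w$ solve (4.1) on $L$. Then $\hat\gamma$ is the induced metric on the graph $z=f_0+w$ in $L\times\mathbb R$. The upward unit normal $\nu$ of the graph satisfies $\langle\nu,\partial_z\rangle=\Theta$, and its mean curvature is $H=\operatorname{div}\nu=-\lambda w$. Let $A$ be its second fundamental form. Vertical translations are isometries, so
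$$\Delta_{\hat\gamma}\Theta+\big(|A|^2+\operatorname{Ric}(\nu,\nu)\big)\Theta=-\lambda\langle\xi,dw\rangle_{\hat\gamma}.$$
Moreover,
$$\langle\xi,dw\rangle_{\hat\gamma}=\Theta^2\big(|\xi|_\gamma^2-\langle\xi,\omega\rangle_\gamma\big)\ge1-\Theta^2-\Theta|\omega|_\gamma .\tag{4.3}$$
It follows that
$$\Theta^{-1}\Delta_{\hat\gamma}\Theta\le-|A|^2-\operatorname{Ric}(\nu,\nu)+\lambda|\omega|_\gamma .\tag{4.4}$$
Combined with the Gauss equation $R_{\hat\gamma}=R_\gamma-2\operatorname{Ric}(\nu,\nu)+H^2-|A|^2$, this gives (4.2), as in [SY].

*Step 2: a priori estimates.* Suppose that the solution $w$ lies in the uniform Hölder space $C_b^{2,\alpha}(L)$. By Schauder theory all its derivatives are bounded, so $\hat\gamma$ is complete with bounded curvature. The maximum principle applied to $\pm w$ gives $|\lambda w|\le C$.

The function $w$ is the restriction to the graph of $z-f_0$, which has bounded gradient and Hessian on $L\times\mathbb R$. Since $|H|\le C$, we obtain $|\Delta_{\hat\gamma}w|\le C$.

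Following Korevaar [Ko], consider $\psi=aw-\log\Theta$ for a constant $a>0$. By (4.4),
$$\Delta_{\hat\gamma}\psi\ge|d\log\Theta|_{\hat\gamma}^2-C(1+a).$$
Along an Omori–Yau sequence for $\psi$ we have $d\log\Theta=a\,dw+o(1)$, and hence
$$a^2|dw|_{\hat\gamma}^2\le C(1+a)+o(1).$$
Fix $a$, depending only on $C$, so large that this forces $|dw|_{\hat\gamma}\le\frac12$ eventually. As $|\xi|_{\hat\gamma}\le1$, inequality (4.3) then gives $\Theta^2+\Theta|\omega|_\gamma\ge\frac12$ along the sequence. This bounds $\sup\psi$, and therefore bounds $|dw|_\gamma$ on all of $L$.

Equation (4.1) is now uniformly elliptic with controlled constants. The interior Hölder estimate for the gradient [GT, Theorem 13.1] and the Schauder estimates bound all derivatives of $w$.

*Step 3: existence and uniqueness on $L$.* Replace $\omega$ by $\tau\omega$ for $\tau\in[0,1]$. When $\tau=0$, the function $w=0$ is a solution.

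The linearization at any solution has the form $\psi\mapsto\operatorname{div}(\mathbf a\,d\psi)-\lambda\psi$, with $\mathbf a$ uniformly positive definite and of class $C_b^{1,\alpha}$. This operator is an isomorphism $C_b^{2,\alpha}(L)\to C_b^{\alpha}(L)$. Injectivity follows from the maximum principle. For surjectivity, solve Dirichlet problems on an exhaustion of $L$, use constants as barriers, and apply the interior Schauder estimates.

The set of $\tau$ for which a solution exists is thus open, and it is closed by Step 2. The difference of two solutions satisfies a homogeneous linear equation of the same form, so the solution is unique in $C_b^{2,\alpha}(L)$. In particular, it is invariant under deck transformations. This defines $w$ on every leaf, and hence on $M$.

*Step 4: transverse continuity.* Let $x_i\to x$ in $M$, and let $\pi:(L,o)\to(M,x)$ be the universal covering of the leaf through $x$. Loops in $L$ have trivial holonomy. So on each compact domain of $L$ containing $o$ there are, for large $i$, local diffeomorphisms $\pi_i$ into the leaf through $x_i$ such that $\pi_i(o)=x_i$ and $\pi_i\to\pi$ smoothly.

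By Step 2, every subsequence of $w\circ\pi_i$ has a further subsequence that converges smoothly on compact sets. The limit solves (4.1) on $L$ and lies in $C_b^{2,\alpha}(L)$, so it equals $w\circ\pi$ by uniqueness. Thus $w$ is tangentially smooth. ∎

**Lemma 4.3.** *Let $\gamma$ and $\omega$ be as in Lemma 4.2. Let $T\ge0$ be a continuous symmetric $2$-tensor on $F$ with $R_\gamma>\operatorname{tr}_\gamma T$. Then there are a leafwise metric $\gamma'$ and a function $w'$, both tangentially smooth, such that*
$$R_{\gamma'}>\operatorname{tr}_{\gamma'}T+|\omega+dw'|_{\gamma'}^2 .$$

**Proof.** Choose $\delta>0$ with $R_\gamma-\operatorname{tr}_\gamma T>2\delta^2$, and then $\lambda>0$ with $2\lambda|\omega|_\gamma\le\delta^3$. Apply Lemma 4.2 to $\omega/\delta$ and set $w'=\delta w$, so that $\omega+dw'=\delta\xi$. Since $\hat\gamma\ge\gamma$ and $|\xi|_{\hat\gamma}\le1$, inequality (4.2) gives
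$$R_{\hat\gamma}-2\Theta^{-1}\Delta_{\hat\gamma}\Theta>\operatorname{tr}_\gamma T+\delta^2\ge\operatorname{tr}_{\hat\gamma}T+|\omega+dw'|_{\hat\gamma}^2 .$$
For $\gamma'=\Theta^{2/(p-1)}\hat\gamma$, the conformal change formula gives
$$\Theta^{\frac2{p-1}}R_{\gamma'}=R_{\hat\gamma}-2\Delta_{\hat\gamma}\log\Theta-\frac{p-2}{p-1}|d\log\Theta|_{\hat\gamma}^2\ge R_{\hat\gamma}-2\Theta^{-1}\Delta_{\hat\gamma}\Theta .$$
Combine the two inequalities and divide by $\Theta^{2/(p-1)}$. ∎

**Proof of Theorem 1.3.** In a foliation chart, the flag and its conformal structures do not depend on $x$, so they are tangentially smooth. Let $q_i$ be the rank of $Q_i/Q_{i-1}$. Choose a tangentially smooth metric $h_i$ on this quotient in the given conformal class.

Invariance of the class means that $\nabla h_i=2\omega_i\otimes h_i$ for a leafwise $1$-form $\omega_i$. This form is closed because $\nabla$ is flat. Replacing $h_i$ by $e^{2w_i}h_i$ replaces $\omega_i$ by $\omega_i+dw_i$.

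Apply Lemma 4.3 successively to $\sqrt{q_1}\,\omega_1,\dots,\sqrt{q_k}\,\omega_k$. At step $i$, take $T=\sum_{j<i}q_j\,\omega_j\otimes\omega_j$, using the forms already modified. After rescaling the $h_i$ accordingly, we obtain a tangentially smooth leafwise metric $\gamma'$ with
$$R_{\gamma'}>\sum_{i=1}^kq_i|\omega_i|_{\gamma'}^2 .$$

It remains to suppress the off-diagonal part of the connection. We do this by rescaling, as for the almost isometric structures of Connes [Co]. Use orthogonal complements for a smooth metric to identify $Q$ with $\bigoplus_iQ_i/Q_{i-1}$, and set $h=\bigoplus_i\rho^{2i}h_i$.

The off-diagonal blocks of $\nabla$ map the $j$-th summand to the $i$-th only when $i<j$, and their $h$-norms are $O(\rho^{i-j})$. Hence, uniformly as $\rho\to\infty$,
$$\tfrac14|\nabla h|^2\longrightarrow\sum_iq_i|\omega_i|_{\gamma'}^2 .$$
So $R_{\gamma'}>\frac14|\nabla h|^2$ for large $\rho$. This strict inequality persists when $\gamma'$ and $h$ are replaced by close smooth approximations. Lemma 4.1 completes the proof. ∎

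**Proof of Corollary 1.7.** There is nothing to prove in codimension zero, and codimension one is Corollary 1.6(a). Since $p\ge2$, the only other case is $n=4$ and $p=2$.

In that case the leaves are complete surfaces with Gaussian curvature bounded below by a positive constant. By the Bonnet–Myers theorem, they are compact and have finite fundamental group. Reeb's local stability theorem then gives each leaf a saturated neighborhood of the form $\tilde L\times_GD^2$, where the finite group $G$ acts orthogonally on $D^2$.

The leaf space is therefore a compact orbifold. A Riemannian metric on it pulls back to a metric $h$ on $Q$ with $\nabla h=0$, and Lemma 4.1 applies. ∎

## References

[Ba] R. Bartnik, *Quasi-spherical metrics and prescribed scalar curvature*, J. Differential Geom. 37 (1993).

[BH] M.-T. Benameur and J. L. Heitsch, *Enlargeability, foliations, and positive scalar curvature*, Invent. Math. 215 (2019).

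[Co] A. Connes, *Cyclic cohomology and the transverse fundamental class of a foliation*, in Geometric Methods in Operator Algebras (Kyoto, 1983), Longman, 1986.

[DKN] B. Deroin, V. Kleptsyn and A. Navas, *Sur la dynamique unidimensionnelle en régularité intermédiaire*, Acta Math. 199 (2007).

[Ga] L. Garnett, *Foliations, the ergodic theorem and Brownian motion*, J. Funct. Anal. 51 (1983).

[GT] D. Gilbarg and N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[Gr] M. Gromov, *Four lectures on scalar curvature*, in Perspectives in Scalar Curvature, Vol. 1, World Scientific, 2023.

[Ko] N. Korevaar, *An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation*, Proc. Sympos. Pure Math. 45, Part 2 (1986).

[Le] C. LeBrun, *Kodaira dimension and the Yamabe problem*, Comm. Anal. Geom. 7 (1999).

[OR] O. A. Oleinik and E. V. Radkevich, *Second Order Equations with Nonnegative Characteristic Form*, Plenum, 1973.

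[Om] H. Omori, *Isometric immersions of Riemannian manifolds*, J. Math. Soc. Japan 19 (1967).

[OA] OpenAI, *Positive scalar curvature forces rational inessentiality*, preprint, 2026, github.com/openai/math.

[Pe] J. Petean, *Computations of the Yamabe invariant*, Math. Res. Lett. 5 (1998).

[SY] R. Schoen and S.-T. Yau, *Proof of the positive mass theorem. II*, Comm. Math. Phys. 79 (1981).

[Th] W. P. Thurston, *Existence of codimension-one foliations*, Ann. of Math. 104 (1976).

[WW] W. Wang and G. Wei, *Diffusion and reaction in the quasi-spherical equation: mean curvature deformations for fill-ins*, arXiv:2609.13999.

[Wi] E. Witten, *Monopoles and four-manifolds*, Math. Res. Lett. 1 (1994).

[Zh] W. Zhang, *Positive scalar curvature on foliations*, Ann. of Math. 185 (2017).

[Zi] R. J. Zimmer, *Positive scalar curvature along the leaves*, Appendix C in C. C. Moore and C. Schochet, Global Analysis on Foliated Spaces, MSRI Publ. 9, Springer, 1988.
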